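\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{introA}{Theorem~\ref{bijection}}
\newtheorem*{introB}{Theorem~\ref{generators}}
\newtheorem*{introC}{Corollary~\ref{dual}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbf B}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Real Schur roots and twists of a punctured disc]{Real Schur roots, Coxeter groups, and twists of a punctured disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the real Schur roots of an arbitrary acyclic quiver are in bijection with the arcs in a punctured disc, taken modulo an explicit finite set of twists. To this end, we find generators for the stabilizer of the simple reflections of any Coxeter group under the Hurwitz action. It follows that every dual Artin group is isomorphic to the corresponding Artin group. We also give a counterexample to a conjecture of K.~Lee on non-decreasing curves.
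\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $Q$ be an acyclic quiver with vertices $1,\dots,n$, numbered so that all arrows go from smaller to larger vertices. The dimension vector of a rigid indecomposable representation of $Q$ is called a {\em real Schur root}. Let $D$ be a disc with interior marked points $p_1,\dots,p_n$ and a basepoint on the boundary. An {\em arc} is a simple curve from the basepoint to a marked point. Every arc determines a reflection in the Weyl group of $Q$, and hence a positive real root (see Section~\ref{arcs}). We address the following question:
\begin{itemize}
\item {\em Can the real Schur roots of $Q$ be parametrized by arcs? In particular, when do two arcs determine the same root?}
\end{itemize}

In~\cite{LL}, K.-H.~Lee and K.~Lee conjectured that the roots of arcs are exactly the real Schur roots. In~\cite{FT}, Felikson and Tumarkin proved that arcs and real Schur roots are in bijection if $Q$ is {\em $2$-complete}, i.e. if any two vertices are joined by at least two arrows, and asked about other acyclic quivers. Nguyen~\cite{Ng} proved the Lee -- Lee conjecture in general. This provides a surjection from arcs to real Schur roots, but does not describe its fibres. For example, a quiver of type $A_2$ has infinitely many arcs and three positive roots.

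We describe the fibres for all acyclic quivers. Place the points $p_i$ on a horizontal line above the basepoint, and let $\tau_{ij}$ be the half twist along a curve which joins $p_i$ to $p_j$ below this line. Put $m_{ij}=2$, $3$ or $\infty$ if the number of arrows between $i$ and $j$ is zero, one, or at least two, respectively. Define a subgroup of the braid group $\B_n$ of $D$ by
\begin{equation}\label{G}
G=\langle\,\tau_{ij}^{m_{ij}}\mid i<j,\ m_{ij}<\infty\,\rangle .
\end{equation}

\begin{introA}
For every acyclic quiver, assigning to an arc its root induces a bijection between $G$-orbits of arcs and real Schur roots. It also induces a bijection between $G$-orbits of $n$-tuples of non-intersecting arcs and complete exceptional sequences.
\end{introA}

The group $G$ is trivial precisely when $Q$ is $2$-complete, and in this case we recover the bijection of~\cite{FT}.

Formula~\eqref{G} makes sense for any Coxeter group $W$ with simple reflections $s_1,\dots,s_n$ and labels $m_{ij}$, and we work in this generality. The fundamental group of the punctured disc maps onto $W$. Denote by $H\subset\B_n$ the group of braids preserving this map; in other terms, $H$ is the stabilizer of $(s_1,\dots,s_n)$ under the Hurwitz action. Our main result is the following.

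\begin{introB}
For every Coxeter system of finite rank and every ordering of its simple reflections, $H=G$.
\end{introB}

The group $H$ was determined by Catanese and Wajnryb~\cite{CW} in type $A$, and by D\"orner~\cite{Do} in types $A$, $D$, $E$ (see also~\cite{Lo}). Bessis~\cite{Be2} showed that it is trivial if all labels are infinite. In~\cite{OB}, O'Brien proved that arcs with the same reflection are $G$-equivalent if all $m_{ij}\ge4$; he reports that an unpublished preprint of Kluitmann contains a version for $m_{ij}\ge 3$.

The Coxeter element $c=s_1\cdots s_n$ defines a {\em dual Artin group}, which is conjectured to be isomorphic to the Artin group of $W$. This is known for finite groups~\cite{Be1,BW}, affine groups~\cite{MS}, groups of rank three~\cite{DPS}, certain combinations of these~\cite{Re}, and groups with all $m_{ij}\ge4$~\cite{OB}. Following the approach through $G$ proposed in~\cite{OB}, we obtain the general case.

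\begin{introC}
For every Coxeter system of finite rank and every Coxeter element, the dual Artin group is canonically isomorphic to the Artin group.
\end{introC}

One may also try to choose a preferred arc in each fibre. K.~Lee conjectured that every real Schur root is represented by a {\em non-decreasing} curve, and Hong~\cite{Ho} proved this in types $A$, $D$, $E_6$ and $E_7$. We show in Proposition~\ref{counter} that this conjecture fails already in rank three.

Theorem~\ref{generators} is proved by induction on $n$. In rank three we use the Farey tessellation and a growth argument of the kind applied by Bowditch~\cite{Bo} to Markoff triples. In higher rank we consider a graph of simple loops in $D$, and shorten paths in this graph with respect to the length function of $W$. The elementary step is the removal of peaks from~\cite{BDSW}; the Bruhat order on prefixes of a Coxeter element was also studied, for finite groups, in~\cite{BJ}. The induction relies on the fact that such prefixes are again Coxeter elements (Theorem~\ref{prefix}). For quivers this follows from the work of Hubery and Krause~\cite{HK}, and for general Coxeter groups it is proved in a recent preprint of Wegener~\cite{We}.

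Section~\ref{setup} collects the facts on Coxeter groups and arcs that we need. Section~\ref{three} deals with groups of rank at most three, and Section~\ref{general} contains the inductive step. In Section~\ref{roots} we return to quivers, derive the corollary on Artin groups, and present the counterexample.

\section{Reflections, arcs and twists}\label{setup}

In this section we fix notation and state the known results used below.

\subsection{Coxeter groups}
Let $W$ be a Coxeter group with ordered simple reflections $s_1,\dots,s_n$ and labels $m_{ij}$. It acts on a real vector space with basis $\alpha_1,\dots,\alpha_n$, preserving the symmetric form
$$(\alpha_i,\alpha_i)=2,\qquad (\alpha_i,\alpha_j)=-a_{ij},\quad\text{where } a_{ij}=2\cos(\pi/m_{ij})\text{ for }i\ne j.$$
We write $|w|$ for the length and $\le$ for the Bruhat order, see~\cite{BB}. If $r$ is a reflection with positive root $\beta$, then $w$ and $wr$ are comparable, and $wr<w$ if and only if $w\beta$ is negative.

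A subgroup $W'$ generated by reflections is a Coxeter group with respect to its {\em canonical generators}, and its reflections are the reflections of $W$ that it contains. We use two results of Dyer~\cite{Dy1,Dy2}.
\begin{itemize}
\item[(D1)] Every coset $wW'$ has a unique element $z$ of minimal length. For $y\in W'$ and a reflection $r\in W'$, one has $zyr<zy$ in $W$ if and only if $yr<y$ in the Coxeter group $W'$.
\item[(D2)] Put $C=\{2\cos(\pi/m)\mid m=2,3,\dots\}\cup[2,\infty)$. If positive roots $\beta_1,\dots,\beta_k$ satisfy $-(\beta_i,\beta_j)\in C$ for $i\ne j$, then their reflections are the canonical generators of the group they generate.
\end{itemize}

\subsection{Factorizations}
A {\em Hurwitz move} on a tuple of elements of a group replaces consecutive entries $(a,b)$ by $(aba^{-1},a)$ or by $(b,b^{-1}ab)$. A {\em factorization} of $c=s_1\cdots s_n$ is an $n$-tuple of reflections with product $c$. The element $c$ is not a product of fewer than $n$ reflections~\cite{BDSW}.

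\begin{theorem}[\cite{We}, Main Theorem]\label{prefix}
Let $u$ be the product of $k$ consecutive entries of a factorization of $c$, and let $W'$ be the group generated by these entries. Then all $k$-tuples of reflections with product $u$ are related by Hurwitz moves, and one of them consists of the canonical generators of $W'$.
\end{theorem}

The case $k=n$ is due to Igusa and Schiffler~\cite{IS}. For labels in $\{2,3,\infty\}$ the theorem follows from~\cite{HK}, see~\cite[Section~3]{We}. This class of groups is closed under taking reflection subgroups, so it is sufficient for our results on quivers.

The Weyl group of an acyclic quiver is the Coxeter group with the labels defined in the introduction. Its reflections are in bijection with the positive real roots of the quiver.

\begin{theorem}[\cite{IS}, see also~\cite{HK}, Proposition 4.6]\label{IS}
For an acyclic quiver, taking reflections in dimension vectors gives a bijection between complete exceptional sequences and factorizations of $c$. A positive real root is a Schur root if and only if its reflection occurs in a factorization of $c$.
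\end{theorem}

\subsection{Arcs and fans}\label{arcs}
As in~\cite{FT}, we draw $D$ as the compactified upper half-plane, with $p_1,\dots,p_n$ placed from left to right on a horizontal line and the basepoint $o$ on the real axis. Let $\ell_i$ be the vertical ray going up from $p_i$. The group $F=\pi_1(D\setminus\{p_1,\dots,p_n\},o)$ is freely generated by loops $x_1,\dots,x_n$, where $x_i$ crosses $\ell_i$ once from left to right and meets no other ray. Define $\rho\colon F\to W$ by $\rho(x_i)=s_i$.

Arcs avoid the boundary and the marked points except at their ends, and are considered up to isotopy. We identify an arc $\gamma$ with the element of $F$ given by the clockwise loop around it. If $\gamma$ crosses $\ell_{i_1},\dots,\ell_{i_l}$ and ends at $p_k$, then its reflection is
$$\rho(\gamma)=s_{i_1}\cdots s_{i_l}\,s_k\,s_{i_l}\cdots s_{i_1}.$$

A {\em fan} is a clockwise ordered $n$-tuple $g=(g_1,\dots,g_n)$ of arcs meeting only at $o$. The {\em initial fan} is $(x_1,\dots,x_n)$. For $J\subset\{1,\dots,n\}$, we denote by $g_J$ the product of the $g_j$, $j\in J$, in increasing order; $x_J$ and $s_J$ have the same meaning. The braid group $\B_n$ is the mapping class group of the marked disc, and it acts on $F$ fixing $x_1\cdots x_n$. The following facts are classical, see~\cite{Be2,FM}.
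\begin{itemize}
\item[(F1)] The group $\B_n$ acts simply transitively on fans. The fans are also exactly the tuples obtained from the initial one by Hurwitz moves. Every arc is the first entry of a fan.
\item[(F2)] The element $v=g_1\cdots g_k$ is represented by a simple loop. This loop cuts $D$ into two discs, with fans $(g_1,\dots,g_k)$ and $(g_{k+1},\dots,g_n)$. The stabilizer of $v$ in $\B_n$ is the product of the braid groups of these discs. Thus, the fans with $k$-th partial product $v$ are the concatenations of a fan of the first disc and a fan of the second one.
\end{itemize}
By (F1) and Theorem~\ref{prefix}, the images of fans under $\rho$ are exactly the factorizations of $c$. Put
$$H=\{h\in\B_n\mid \rho\circ h=\rho\}.$$
Since the entries of a fan generate $F$, {\em two fans have the same image if and only if they lie in one $H$-orbit}.

\subsection{Twists}
A {\em segment} is an isotopy class of simple curves joining two distinct marked points and avoiding the others. We denote by $\tau_e$ the half twist along a segment $e$. For a fan $g$, let $e_{ij}(g)$ be the segment obtained by pushing the union of the arcs $g_i$ and $g_j$ off the basepoint, and let $\tau_{ij}(g)$ be its half twist. If $i,j\in J$, then $e_{ij}(g)$ lies inside the simple loop $g_J$, so
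\begin{equation}\label{fix}
\tau_{ij}(g)\text{ fixes }g_J\text{ whenever }i,j\in J.
\end{equation}
For the initial fan we write $e_{ij}$ and $\tau_{ij}$. These twists are the band generators of~\cite{BKL}, and $G$ is defined by~\eqref{G}.

\begin{lemma}\label{braidrel}
A homomorphism $\psi$ from $F$ to a group satisfies $\psi\circ\tau_{ij}^m=\psi$ if and only if $a=\psi(x_i)$ and $b=\psi(x_j)$ satisfy the braid relation $aba\cdots=bab\cdots$ with $m$ letters on each side. In particular, $G\subset H$.
\end{lemma}

\begin{proof}
Take a fan beginning with $x_i,x_j$. The twist $\tau_{ij}$ acts on it as a Hurwitz move on the first two entries. The $m$-th power of this move fixes $(a,b)$ exactly when the braid relation holds.
\end{proof}

\section{Groups of rank at most three}\label{three}

In this section we establish the base of the induction.

\begin{prop}\label{base}
If $n\le3$, then $H=G$.
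\end{prop}

For $n\le2$ this follows from Lemma~\ref{braidrel}. Let $n=3$, and suppose first that some $s_k$ commutes with both other generators $s_i$ and $s_j$. Then $s_k$ is not conjugate to them, so every $h\in H$ fixes $p_k$. Forgetting $p_k$, we obtain a braid on two strands which preserves the map to $W/\langle s_k\rangle$. By the case $n=2$, we can make this braid trivial by multiplying $h$ by an element of $G$. The kernel of the forgetful map is generated by $\tau_{ik}^2$ and $\tau_{jk}^2$, so $h\in G$.

For the rest of the section, $W$ is irreducible of rank three. Thus, at most one label is equal to $2$.

\subsection{Weights on the Farey tessellation}
We recall the standard description of $\B_3$, see~\cite{FM,BKL}. The segments are the vertices of the Farey tessellation. Its triangles are the triples $T(g)=\{e_{12}(g),e_{13}(g),e_{23}(g)\}$, and its dual graph is a tree. Let $T_0$ be the triangle of the initial fan. The neighbors of a vertex $e$ form a sequence $(f_j)_{j\in\Z}$, which $\tau_e$ shifts by one. The stabilizer of $T_0$ is generated by an element $\delta$ permuting the vertices of $T_0$ cyclically. The center of $\B_3$ is generated by $\delta^3$, which fixes all segments and acts on $F$ as conjugation by $(x_1x_2x_3)^{\pm1}$.

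Choose signs $\varepsilon_i=\pm1$. There is a unique function $\varphi$ on segments such that $\varphi(e_{ij})=(\varepsilon_i\alpha_i,\varepsilon_j\alpha_j)$ and
\begin{equation}\label{markov}
\varphi(e)+\varphi(e')=\varphi(f)\varphi(f')
\end{equation}
for any two adjacent triangles $\{e,f,f'\}$ and $\{e',f,f'\}$. We call $|\varphi(e)|$ the {\em weight} of $e$. A triangle is {\em positive} if the product of the values of $\varphi$ at its vertices is strictly positive. Note that $T_0$ is not positive.

\begin{lemma}\label{weights}
Weights and positivity are $H$-invariant and do not depend on the signs $\varepsilon_i$.
\end{lemma}

\begin{proof}
It suffices to show that for every fan $g$ one can choose roots $\beta_i$ of the reflections $\rho(g_i)$ so that $\varphi(e_{ij}(g))=(\beta_i,\beta_j)$. This holds for the initial fan. The move $g\mapsto(g_1g_2g_1^{-1},g_1,g_3)$ replaces $T(g)$ by the adjacent triangle containing $e_{12}(g)$ and $e_{13}(g)$. Take $(\beta_1,\beta_2)\beta_1-\beta_2$, $\beta_1$, $\beta_3$ as the new roots. Their products are
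$$(\beta_1,\beta_2),\qquad (\beta_1,\beta_2)(\beta_1,\beta_3)-(\beta_2,\beta_3),\qquad (\beta_1,\beta_3),$$
in agreement with~\eqref{markov}. The same computation applies to the other moves.
\end{proof}

A segment $e$ is called {\em standard} if it lies in the $G$-orbit of some $e_{ij}$. In this case its weight is $a_{ij}\le 2$, and $\tau_e^{m_{ij}}\in G$ if $m_{ij}$ is finite. If $T_0$ has a vertex with label $2$, we denote the half twist along this segment by $\tau$.

\begin{lemma}\label{neighbors}
Let $e$ be a standard segment. Then every neighbor of $e$ is standard or has weight at least $2$. Every non-positive triangle containing $e$ lies in the $G$-orbit of $T_0$ or, if $\tau$ is defined, of $\tau T_0$.
\end{lemma}

\begin{proof}
We may assume that $T_0=\{e,f_0,f_1\}$. Let $m$ be the label of $e$. If $m=2$, both statements follow from $\tau_e^2\in G$. Let $m\ge3$. Choose the signs so that
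$$\varphi(e)=2\cos(\pi/m)>0,\qquad\varphi(f_1)=\mu\ge0,\qquad\varphi(f_0)=-\nu\le0.$$
Put $[j]=\sin(j\pi/m)/\sin(\pi/m)$, or $[j]=j$ if $m=\infty$. By~\eqref{markov},
$$\varphi(f_j)=[j]\mu+[j-1]\nu .$$

Suppose that $\mu\nu\ne0$, so $\mu,\nu\ge1$. It is enough to consider $f_j$ and $\{e,f_j,f_{j+1}\}$ for $0\le j<m$: for finite $m$ we use $\tau_e^m$, and for $m=\infty$ we can exchange the roles of $f_0$ and $f_1$. We have $\varphi(f_j)\ge2$ for $2\le j<m$, and $\varphi(f_j)>0$ for $1\le j\le m$. Both statements follow.

Otherwise we may assume that $\nu=0$ and $\mu\ge1$, so $\tau=\tau_{f_0}$. The triangle $\{e,f_j,f_{j+1}\}$ is positive unless $j=0$ or $j=-1$ (modulo $m$, if $m$ is finite). These values give $T_0$ and $\tau^{\pm1}T_0$, which proves the second statement.

For the first one, we may assume $|j|\le m/2$. The segment $f_{-1}=\tau^{\pm2}f_1$ is standard. If $|j|\ge3$, then $m\ge6$, and the weight of $f_j$ is at least $[3]\ge2$. If $|j|=2$, then $m\ge4$ and the weight is at least $\sqrt2\,\mu$. This is at least $2$ unless $\mu=1$. In the latter case $\tau_{f_1}^3\in G$. The segments $f_2$, $e$, $f_0$ and one of $\tau^{\pm2}e$ are consecutive neighbors of $f_1$, so $f_2$ is standard. The same argument with $f_{-1}$ in place of $f_1$ applies to $f_{-2}$.
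\end{proof}

\begin{lemma}\label{growth}
A triangle without standard vertices is positive.
\end{lemma}

\begin{proof}
Consider the path in the dual tree from $T_0$ to the given triangle, and the last triangle on it which has a standard vertex. The path leaves this triangle through a side with non-standard ends. Let $Y,Z$ be the values of $\varphi$ at these ends, and let $X$ be the value at the remaining, standard, vertex. By Lemma~\ref{neighbors},
\begin{equation}\label{escape}
|Y|\ge2,\qquad |Z|\ge2,\qquad 2|X|\le|YZ|.
\end{equation}
The new value $X'=YZ-X$ has the sign of $YZ$, so the next triangle is positive. Moreover, $|X'|\ge|YZ|/2\ge\max(|Y|,|Z|)$. Hence~\eqref{escape} holds again for the next side crossed by the path, and we conclude by induction.
\end{proof}

\subsection{The stabilizer}
It remains to study the braids taking $T_0$ to $T_0$ or to $\tau T_0$.

\begin{lemma}\label{center}
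If $W$ is infinite, then $H\cap\langle\delta^3\rangle$ is trivial. If $W$ is finite, then $H\cap\langle\delta^3\rangle\subset G$. In type $A_3$, the group $G$ meets the coset $\tau\langle\delta^3\rangle$.
\end{lemma}

\begin{proof}
We have $\delta^{3k}\in H$ if and only if $c^k$ is central in $W$. An infinite irreducible Coxeter group has trivial center, and its Coxeter elements have infinite order~\cite{How}. This proves the first statement.

If $W$ is finite, its labels are $m,3,2$ with $m=3,4,5$, and the order of $c$ modulo the center is $4,3,5$ respectively. So we need to show that $G$ contains $\delta^{12}$, $\delta^9$, $\delta^{15}$ respectively. Let $a,b,d$ be the half twists along the vertices of $T_0$ with labels $m,3,2$. Inverting all three of them if necessary, and replacing $\delta$ by its inverse if necessary, we have $ab=bd=da=\delta$. Then
$$b=a^{-1}da,\qquad ada=dad,\qquad (ad)^3=(a^2d)^2=(d^2a)^2=\delta^3 .$$
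Therefore, $G$ contains the element
$$\theta=a^mb^3d^2=a^{m-1}d^3ad^2=a^{m-1}da^{-1}\delta^3,$$
which is conjugate in $\B_3$ to $a^{m-2}d\,\delta^3$. For $m=3$ we get $\theta^3=\delta^{12}$, and for $m=4$ we get $\theta^2=\delta^9$. For $m=5$, the element $a^3d$ is conjugate to $a^2da=(ad)^2$, so $\theta^3=\delta^{15}$. Finally, if $m=3$, then $G$ contains $d^2$ and $\theta a^3=a^2da^2\delta^3=d^{-1}\delta^6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{base}]
Let $h\in H$. The triangle $hT_0$ is not positive by Lemma~\ref{weights}. By Lemmas~\ref{neighbors} and~\ref{growth}, after multiplying $h$ by an element of $G$ we have $h=\delta^k$ or $h=\tau\delta^k$. If no label is equal to $2$, then $W$ is infinite and $h=\delta^k$, so Lemma~\ref{center} applied to $h^3$ gives $k=0$.

Otherwise, $T_0$ and $\tau T_0$ have the same unique vertex of weight zero. It is fixed by $h$, and hence by $\delta^k$, so $3$ divides $k$. If $h=\delta^k$, then $h\in G$ by Lemma~\ref{center}. Let $h=\tau\delta^k$. Then $k\ne0$ since $\tau\notin H$, and $\delta^{2k}=\tau^{-2}h^2\in H$. So $W$ is finite. Further, $h$ takes one of the other two vertices of $T_0$ to the remaining one, so their weights coincide and $W$ is of type $A_3$. By Lemma~\ref{center}, $h$ is a product of an element of $G$ and an element of $H\cap\langle\delta^3\rangle\subset G$.
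\end{proof}

\section{Fans on the Bruhat graph}\label{general}

In this section we prove that $H=G$ in any rank. We view a fan as a path from $1$ to $c$ in $W$, and simplify these paths using the Bruhat order.

\begin{definition}
The {\em vertices} of a fan $g$ are the elements $g_1\cdots g_k\in F$ with $0<k<n$. The number $k$, which is the exponent sum, is the {\em type} of the vertex. Let $\Gamma$ be the graph on the vertices of all fans, in which two vertices are joined if they belong to a common fan. The {\em path} of $g$ is the sequence $u_k=\rho(g_1\cdots g_k)$, $0\le k\le n$.
\end{definition}

We regard a fan as a complete subgraph of $\Gamma$. A Hurwitz move changes only one vertex of a fan, so $\Gamma$ is connected for $n\ge3$.

\subsection{Peaks and valleys}
Consider a sequence in $W$ whose consecutive terms differ by reflections. An interior term is a {\em peak} if it is greater than both adjacent terms. A sequence without peaks is a {\em valley}. A valley first decreases and then increases (either part may be empty), so each of its interior terms is smaller than one of its ends. The next lemma comes from~\cite{BDSW}.

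\begin{lemma}\label{peak}
If $u_k$ is a peak of the path of a fan, then Hurwitz moves on the entries $g_k,g_{k+1}$ can replace $u_k$ by a smaller element.
\end{lemma}

\begin{proof}
The reflections $\rho(g_k)$ and $\rho(g_{k+1})$ are distinct and generate a dihedral group $W'$. The elements $u_{k-1}\ne u_{k+1}$ lie in one coset of $W'$, so one of them, say $w$, is not minimal in it. By (D1), there is a reflection $r\in W'$ with $wr<w<u_k$. Hurwitz moves can turn the first entry of our pair of reflections into any reflection of $W'$, in particular into $u_{k-1}^{-1}wr$.
\end{proof}

We call this operation {\em lowering} a peak. It decreases $\sum|u_k|$ and changes no other vertex. Thus, keeping any chosen vertices of a fan fixed, we can remove all peaks at the other positions in finitely many steps.

For $0\le q\le n$ put $I_q=\{1,\dots,q\}$. We call a fan a {\em $q$-valley} if the sequence $s_{I_q}^{-1}u_0,\dots,s_{I_q}^{-1}u_n$ is a valley. Examples are obtained as follows. Let $J$ decrease from $I_q$ to $\emptyset$, and then let $K$ increase from $\emptyset$ to $I_n\setminus I_q$, by one element at a time. The elements
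\begin{equation}\label{model}
x_{I_q}x_J^{-1},\quad\text{followed by}\quad x_{I_q}x_K,
\end{equation}
are the partial products of a fan. Indeed, Hurwitz moves can take any entry of a tuple to either end without changing the other entries, and we apply this repeatedly to $(x_1,\dots,x_q)$ and to $(x_{q+1},\dots,x_n)$. Denote by $\Sigma_q\subset\Gamma$ the union of the fans~\eqref{model}. We also put $y_i=x_{I_n\setminus\{i\}}$.

\begin{lemma}\label{valleys}
The $q$-valleys are exactly the $H$-translates of the fans~\eqref{model}. If $n\ge3$ and $H=G$, then their union $H\Sigma_q$ is connected.
\end{lemma}

\begin{proof}
The sequence $s_{I_q}^{-1}u_k$ starts at $s_q\cdots s_1$ and ends at $s_{q+1}\cdots s_n$. If it is a valley, its lowest term lies below both ends, and so equals $1$. The ends have lengths $q$ and $n-q$, and there are $n$ steps. Hence each of the first $q$ steps deletes one letter, and each of the others inserts one letter. So the fan has the same image as one of the fans~\eqref{model}. This proves the first statement, the converse being clear.

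Let $n\ge3$. Interchanging two consecutive deletions or insertions changes only one vertex of a fan, so $\Sigma_q$ is connected. Given a twist $\tau_{jk}$, choose $i\ne j,k$. By~\eqref{fix}, the twist fixes $y_i$ and $x_{I_n}y_i^{-1}$. The former is a vertex of $\Sigma_q$ if $i>q$, and the latter is one if $i\le q$. Thus every generator of $G$ fixes a vertex of $\Sigma_q$, and $G\Sigma_q$ is connected.
\end{proof}

\subsection{Vertices of type one}
The next lemma explains how $q$-valleys arise in the induction.

\begin{lemma}\label{typeone}
Every vertex $v$ of type $1$ belongs to a fan whose image $(t_1,\dots,t_n)$ has the following properties:
\begin{enumerate}
\item $t_2,\dots,t_n$ are the canonical generators of $W'=\langle t_2,\dots,t_n\rangle$;
\item the minimal element of $t_1W'$ is $t_1t_2\cdots t_{q+1}$ for some $0\le q\le n-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{prefix}, we can satisfy (1). Put $c'=t_2\cdots t_n$ and write $c=zw$, where $z$ is minimal in $cW'=t_1W'$ and $w\in W'$. We claim that for any reflection $r\in W'$
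\begin{equation}\label{suffix}
wr<w\quad\text{implies}\quad c'r<c'.
\end{equation}

Let $E$ be the Euler form: $E(\alpha_i,\alpha_j)$ is equal to $(\alpha_i,\alpha_j)$, $1$ or $0$ for $i<j$, $i=j$ or $i>j$, respectively. Then $E(\beta,\beta')+E(\beta',\beta)=(\beta,\beta')$. The roots $\beta_i$ of the reflections $t_i$ satisfy $E(\beta_j,\beta_i)=0$ for $i<j$. Indeed, this holds for the simple roots and is preserved by Hurwitz moves, which replace $(\beta,\beta')$ by the pair $\beta'-(\beta,\beta')\beta,\ \beta$ or by the pair $\beta',\ \beta-(\beta,\beta')\beta'$.

If $wr<w$, then $cr<c$ by (D1). So the positive root of $r$ is $\eta=s_n\cdots s_{j+1}\alpha_j$ for some $j$. Its coordinates are $\eta_i=0$ for $i<j$, $\eta_j=1$, and $\eta_i=-\sum_{l<i}\eta_l(\alpha_l,\alpha_i)$ for $i>j$. This means that $E(\eta,\beta)$ is the $j$-th coordinate of $\beta$, for every vector $\beta$. Since $r\in W'$, the root $\eta$ lies in the span of $\beta_2,\dots,\beta_n$, so the $j$-th coordinate of $\beta_1$ is zero. Therefore, $c'\eta=t_1c\eta$ has the same $j$-th coordinate as $c\eta=-s_1\cdots s_{j-1}\alpha_j$, namely $-1$. Hence $c'\eta$ is negative, which proves~\eqref{suffix}.

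By (D1), the implication~\eqref{suffix} is an inclusion of inversion sets in $W'$. So some reduced word for $c'$ in $W'$ ends with a reduced word for $w$, see~\cite[Proposition~3.1.3]{BB}. Reduced words for $c'$ differ by transpositions of commuting generators, and these are Hurwitz moves. We may thus assume that $w=t_{q+2}\cdots t_n$, and then $z=cw^{-1}=t_1\cdots t_{q+1}$.
\end{proof}

\subsection{Shortening paths in $\Gamma$}
Let $\Gamma_0$ be the subgraph of $\Gamma$ induced on the vertices $v$ with $\rho(v)\le c$, i.e. with $\rho(v)=s_J$ for some $J$.

\begin{prop}\label{connected}
Let $n\ge4$, and assume that $H=G$ for all Coxeter systems of rank $n-1$. Then $\Gamma_0$ is connected.
\end{prop}

\begin{proof}
Define the {\em height} of a vertex $v$ of type $k$ to be $0$ if $v\in\Gamma_0$, and $|\rho(v)|+k/n$ otherwise. Adjacent vertices have distinct heights unless both lie in $\Gamma_0$. If $\rho(v')<\rho(v)$, then either $v'$ has smaller height than $v$, or both heights are zero.

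For $v\notin\Gamma_0$, let $L(v)$ be the subgraph induced on the neighbors of $v$ of smaller height. It suffices to prove that every $L(v)$ is connected. Indeed, join two vertices of $\Gamma_0$ by a walk in $\Gamma$. If the walk leaves $\Gamma_0$, replace a highest vertex $v$ on it by a walk in $L(v)$. Since the heights lie in $\frac1n\Z_{\ge0}$, after finitely many such steps the walk lies in $\Gamma_0$.

Fix $v\notin\Gamma_0$ of type $k$. Call a fan containing $v$ {\em low} if all its other vertices lie in $L(v)$, and {\em reduced} if its path has no peak except possibly $u_k$. Reduced fans exist by Lemma~\ref{peak}. They are low, since every other interior term of the path is smaller than $\rho(v)$ or smaller than $c$.

Suppose that $1<k<n-1$. A reduced fan shows that $L(v)$ has vertices of type less than $k$ and of type greater than $k$. By (F2), each of the former is adjacent to each of the latter. So $L(v)$ is connected.

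Now let $k=1$ or $k=n-1$, and let $v'\in L(v)$. Take a fan containing $v$ and $v'$, and remove the peaks at all other positions. Every other interior term of its path is then smaller than one of $\rho(v)$, $\rho(v')$, $c$, so the fan is low. Next, lower peaks keeping only $v$ fixed. At each step the fan stays low, and only one of its $n-2\ge2$ vertices in $L(v)$ changes. Thus $v'$ is connected in $L(v)$ to a reduced fan. It remains to show that the union of the reduced fans stays connected after deleting $v$.

If $k=n-1$, use Theorem~\ref{prefix} to choose a fan $g$ containing $v$ such that $\rho(g_1),\dots,\rho(g_{n-1})$ are the canonical generators of a subgroup $W'$. Regard $(g_1,\dots,g_{n-1})$ as the initial fan of the disc bounded by $v$, with Coxeter group $W'$. By (F2) and (D1), deleting the last entry identifies the reduced fans with the $0$-valleys of this disc.

If $k=1$, choose $g$, $W'$ and $q$ as in Lemma~\ref{typeone}, and regard $(g_2,\dots,g_n)$ as the initial fan of the complementary disc. A fan of this disc with path $(u'_j)$ extends to a fan of $D$ with
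$$u_{j+1}=t_1u'_j=z\,(t_2\cdots t_{q+1})^{-1}u'_j,$$
where $z$ is minimal in $t_1W'$. By (D1), deleting the first entry identifies the reduced fans with the $q$-valleys of this disc.

In both cases $W'$ has rank $n-1\ge3$, so the required union is connected by Lemma~\ref{valleys}.
\end{proof}

\subsection{Generators of the stabilizer}

\begin{theorem}\label{generators}
For every Coxeter system of finite rank and every ordering of its simple reflections, $H=G$.
\end{theorem}

\begin{proof}
We use induction on $n$. By Proposition~\ref{base}, we may assume $n\ge4$.

First, $\Gamma_0=H\Sigma_0$. Indeed, given a vertex or an edge of $\Gamma_0$, take a fan containing it and remove the peaks at all other positions. Then every $u_k$ is of the form $s_J$. The element $u_k$ is a product of $k$ reflections and also of $|J|$ reflections, while $u_k^{-1}c$ is a product of $n-k$ reflections and also of $n-|J|$ reflections. As $c$ requires $n$ reflections, $|J|=k$. So the fan is a $0$-valley, and Lemma~\ref{valleys} applies.

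By Proposition~\ref{connected}, the graph $H\Sigma_0$ is connected. Hence $H$ is generated by the elements $h\in H$ for which $h\Sigma_0$ and $\Sigma_0$ have a common vertex. The vertices $x_J$ of $\Sigma_0$ have distinct images in $W$, so every such $h$ fixes some $x_J$. We show that $h\in G$, considering three cases.

(a) Suppose that $h$ fixes $y_j$. By (F2), $h$ is a braid of the disc bounded by $y_j$. The inductive assumption for the simple reflections $s_i$, $i\ne j$, gives $h\in G$.

(b) Suppose that $h$ fixes $x_i$. Consider the fan
$$g=(x_i,\ x_i^{-1}x_1x_i,\dots,x_i^{-1}x_{i-1}x_i,\ x_{i+1},\dots,x_n).$$
The positive roots of its last $n-1$ entries are $s_i\alpha_j$ for $j<i$ and $\alpha_l$ for $l>i$. Their pairwise products are of the form $-a_{jl}$ or $-(a_{jl}+a_{ij}a_{il})$. The set $C$ is closed under sums and products, since its elements other than $0$ and $1$ are at least $\sqrt2$. So the corresponding reflections are canonical generators by (D2). By (F2) and the inductive assumption, $h$ is a product of elements of $H$ which are powers of twists $\tau_{kl}(g)$ with $k,l\ge2$. As $n\ge4$, we can omit from $g$ an entry other than $g_1,g_k,g_l$. The product of the remaining entries is one of the $y_j$, and $\tau_{kl}(g)$ fixes it by~\eqref{fix}. Thus $h\in G$ by (a).

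(c) In general, include $x_J$ in a fan~\eqref{model} with $q=0$. Its first vertex is some $x_i$, and its last vertex is some $y_j$. By (F2), $h=h'h''$, where $h'$ changes only the first $|J|$ entries of this fan and $h''$ changes only the others. Both factors preserve the image of the fan, so they lie in $H$. Since $h'$ fixes $y_j$ and $h''$ fixes $x_i$, they lie in $G$ by (a) and (b).
\end{proof}

\section{Real Schur roots as classes of arcs}\label{roots}

We now apply Theorem~\ref{generators} to arcs, and then discuss the choice of representatives.

\subsection{The bijection}

\begin{prop}\label{fibres}
For any Coxeter system of finite rank, $\rho$ induces a bijection from $G$-orbits of fans to factorizations of $c$, and from $G$-orbits of arcs to reflections occurring in these factorizations.
\end{prop}

\begin{proof}
The statement on fans follows from Section~\ref{arcs} and Theorem~\ref{generators}. It implies that the map on arcs is well defined and surjective. Suppose that $\rho(\gamma)=\rho(\gamma')$, and take fans $g$ and $g'$ beginning with $\gamma$ and $\gamma'$. By Theorem~\ref{prefix}, Hurwitz moves on the last $n-1$ entries of $g'$ make the images of the two fans equal. Then $g'=hg$ for some $h\in H=G$, so $\gamma'=h\gamma$.
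\end{proof}

Together with Theorem~\ref{IS}, this gives the following result.

\begin{theorem}\label{bijection}
For every acyclic quiver, assigning to an arc its root induces a bijection between $G$-orbits of arcs and real Schur roots. It also induces a bijection between $G$-orbits of $n$-tuples of non-intersecting arcs and complete exceptional sequences.
\end{theorem}

\subsection{Dual Artin groups}
The {\em Artin group} $A$ is the quotient of $F$ by the braid relations of length $m_{ij}$ between $x_i$ and $x_j$, for all finite labels. The {\em dual Artin group} $A^\vee$ has a generator $[t]$ for every reflection $t$ occurring in a factorization of $c$, and a relation $[t][t']=[tt't][t]$ whenever $t,t'$ are consecutive entries of a factorization. See~\cite[Section~2]{OB} for a comparison with other definitions, and for the reduction to arcs which we use here.

\begin{cor}\label{dual}
For every Coxeter system of finite rank and every Coxeter element, the assignment $x_i\mapsto[s_i]$ defines an isomorphism $A\to A^\vee$.
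\end{cor}

\begin{proof}
Define $\psi\colon F\to A^\vee$ by $\psi(x_i)=[s_i]$. By induction on the number of Hurwitz moves, $\psi(g_k)=[\rho(g_k)]$ for every fan $g$. So $\psi$ is $H$-invariant, and it factors through $A$ by Lemma~\ref{braidrel}.

Conversely, send $[t]$ to the image in $A$ of any arc with reflection $t$. The projection $F\to A$ is $G$-invariant by Lemma~\ref{braidrel}, so this image does not depend on the arc by Proposition~\ref{fibres}. The relations of $A^\vee$ are respected, since every factorization is the image of a fan $g$, and $g_kg_{k+1}g_k^{-1}$ is again an arc. The two homomorphisms are mutually inverse on generators.
\end{proof}

\subsection{Non-decreasing curves}
In this subsection we use the root system of the quiver $Q$, so $-(\alpha_i,\alpha_j)$ is the number of arrows between $i$ and $j$. Consider a simple curve from $o$ to $p_k$ which crosses the rays $\ell_{i_1},\dots,\ell_{i_l}$ transversally, in this order. It is {\em non-decreasing} if the sequence
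$$\alpha_k,\quad s_{i_l}\alpha_k,\quad\dots,\quad s_{i_1}\cdots s_{i_l}\alpha_k$$
is non-decreasing in every coordinate. The conjecture of K.~Lee~\cite[Conjecture~1.2]{Ho} states that every real Schur root is the root of a non-decreasing curve, for some numbering of the vertices compatible with the arrows.

\begin{prop}\label{counter}
For the quiver $1\rightrightarrows2\rightrightarrows3$, the vector $(45,30,4)$ is a real Schur root which is not the root of any non-decreasing curve.
\end{prop}

\begin{proof}
The quiver has only one compatible numbering. Let $t=s_1s_2s_1s_2s_1$, with root $\beta=(3,2,0)$. Since $s_1$ and $s_3$ commute, $(t,\ s_3,\ s_1s_3s_2s_3s_1)$ is a factorization of $c$. Two Hurwitz moves produce the reflection $ts_3ts_3t$, whose root is $ts_3\beta=(45,30,4)$. It is a Schur root by Theorem~\ref{IS}.

Suppose that it is the root of a non-decreasing curve. Reading the curve from $o$, we reduce this vector to a simple root, each time applying some $s_i$ to a vector whose product with $\alpha_i$ is non-negative. The first five steps are forced:
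$$
\begin{array}{c|c|c}
\text{vector}&\text{products with }\alpha_1,\alpha_2,\alpha_3&i\\ \hline
(45,30,4)&30,\ -38,\ -52&1\\
(15,30,4)&-30,\ 22,\ -52&2\\
(15,8,4)&14,\ -22,\ -8&1\\
(1,8,4)&-14,\ 6,\ -8&2\\
(1,2,4)&-2,\ -6,\ 4&3
\end{array}
$$
So the curve begins by crossing $\ell_1,\ell_2,\ell_1,\ell_2,\ell_3$.

Cut $D$ along the rays, and order the boundary of the resulting disc clockwise starting from $o$. The two banks of $\ell_i$ form an interval $S_i$, with $S_1<S_2<S_3$, and they are glued by an order-reversing involution $a\mapsto a^*$ of $S_i$. The curve gives pairwise disjoint chords
$$oa_1,\quad a_1^*a_2,\quad a_2^*a_3,\quad a_3^*a_4,\quad a_4^*a_5,$$
where $a_1,a_3\in S_1$, $a_2,a_4\in S_2$ and $a_5\in S_3$. The third and fourth chords do not cross the first one, so $a_3,a_3^*>a_1$, and therefore $a_3,a_3^*<a_1^*$. The fourth chord does not cross the second one, so $a_4>a_2$, and therefore $a_4^*<a_2^*$. Now $a_3<a_4^*<a_2^*<a_5$, so the third and fifth chords cross. This is a contradiction.
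\end{proof}

\subsection{Further questions}
We finish with two questions which our arguments leave open.

\begin{question}
What are defining relations for the generators $\tau_{ij}^{m_{ij}}$ of $H$? Some groups of this form were presented by L\"onne~\cite{Lo}.
\end{question}

\begin{question}
A curve is called {\em positive} in~\cite{Ho} if all the roots $s_{i_j}\cdots s_{i_l}\alpha_k$ are positive. Does every $G$-orbit of arcs contain a positive curve?
\end{question}

\end{document}
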